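# Irreducibility of Standard Modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field. To an irreducible tempered representation $\tau$ of a Levi subgroup we attach an explicit product of powers of rank one $\mu$-functions. We prove that a standard module induced from $\tau$ is irreducible if and only if this product is regular at the inducing parameter. Neither $G$ nor $\tau$ is subject to any further condition. The proof rests on a sum formula for the Jantzen filtration.

---

Let $F$ be a non-archimedean local field of any characteristic. Let $G$ be the group of points of a connected reductive $F$-group, not necessarily quasi-split. We fix a maximal split torus $A_0$, with Weyl group $W^G$, and consider only Levi and parabolic subgroups containing $A_0$. For Levi subgroups $L\subseteq M$, let $\mathcal P^M(L)$ be the set of parabolic subgroups of $M$ with Levi factor $L$, and put $\mathcal P(L)=\mathcal P^G(L)$.

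Let $A_L$ be the split center of $L$ and $a_L^*$ the real vector space spanned by the rational characters of $L$. We view these spaces inside $a_0^*$, which carries a $W^G$-invariant scalar product. The unramified twist of a representation $\rho$ of $L$ by $\lambda\in a^*_{L,\mathbb C}$ is written $\rho_\lambda$, so that $\rho_\chi=\rho\otimes|\chi|_F$ for a rational character $\chi$.

If $P=MU$ is a parabolic subgroup and $L\subseteq M$, then $\Sigma_L(P)$ is the set of reduced roots of $A_L$ in $\mathrm{Lie}(U)$, and $\Sigma(P)=\Sigma_M(P)$. The opposite parabolic subgroup is $\overline P=M\overline U$, and $a_M^{*+}$ is the open chamber defined by $P$. The functors $i_P^G$ and $r_P^G$ are normalized induction and Jacquet restriction, and $[\rho:\sigma]$ is the multiplicity of $\sigma$ in $\rho$.

Let $\tau$ be an irreducible tempered representation of $M$ and $\nu\in a_M^{*+}$. When is the standard module $i_P^G\tau_\nu$ irreducible? Suppose that $G$ is quasi-split and $\tau$ is generic. Then it is irreducible exactly when Shahidi's local coefficient is regular at $\nu$. This is the standard module conjecture of [CSh]. Heiermann and Muić [HM] deduced it from the tempered $L$-function conjecture, which was then proved in [HO]. For other $G$ and $\tau$, Whittaker functionals may not exist. Where they do exist, they can give the wrong answer (see **4.3**).

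Our aim is to answer the question for all $G$ and all $\tau$. Let $(L,\sigma)$ belong to the supercuspidal support of $\tau$. For $\alpha\in\Sigma_L(P)$, let $\mu_\alpha(\sigma,\nu)$ be Harish-Chandra's rank one $\mu$-function of $\sigma_\nu$. Put

$$e_\alpha(\tau)=\sum_{Q\in\mathcal P(L),\ \alpha\in\Sigma(Q)}[\,r^M_{Q\cap M}\tau:\sigma\,],\qquad C(\tau,\nu)=\prod_{\alpha\in\Sigma_L(P)}\mu_\alpha(\sigma,\nu)^{e_\alpha(\tau)} .$$

With all exponents equal to $1$, this would be the product formula for the $\mu$-function of $\tau$. We prove in **3.2** that

> *$i_P^G\tau_\nu$ is irreducible if and only if $C(\tau,\cdot)$ is regular at $\nu$.*

The same criterion holds for $i_P^G\pi$ whenever $\pi$ is irreducible and its Langlands exponent is positive on the roots in $U$. Together with the theory of $R$-groups, it decides the irreducibility of $i_P^G\tau_\nu$ for arbitrary $\nu$ (**3.3**) and of every degenerate principal series (**4.1**). It follows from a formula for the Jacquet modules of the sum of the terms of the Jantzen filtration (**2.3**).

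The criterion takes two inputs, which we do not compute in general: the rank one reducibility points of $\sigma$ and the multiplicities of $\sigma$ in the Jacquet modules of $\tau$. The $\mu$-function of $\tau$ alone would not suffice (**4.2**).

For real groups the question was settled by Speh and Vogan [SV]. For $p$-adic groups, apart from the generic case, criteria are known for general linear groups [Z], for classical groups [M], and for supercuspidal $\tau$ ([Mu], [Ka], [Lu]). For blocks with a Hecke algebra of geometric type, the multiplicities in standard modules are expressed by intersection cohomology [So2]. The Jantzen filtration was studied for $GL_n$ by Rogawski [Ro]. It has recently been related to geometry by Ciubotaru [Ci], for graded Hecke algebras with equal parameters, and by Droschl [D], for $GL_n$. We use no Hecke algebras, geometry or Langlands parameters.

The idea of detecting reducibility by a determinant is that of Jantzen's sum formula for Verma modules [J]. The use of the geometric lemma to analyse intertwining operators goes back to Bernstein and Waldspurger [W]; see [MT] for general coefficient rings. For $GL_n$, the integers $m(Q)$ in our formula are, up to a sign convention, the degrees in the quantum shuffle product of [Le].

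**1.** We first attach to an intertwining operator a class in the Grothendieck group. Fix a special maximal compact subgroup $K$ of $G$ in good position with respect to $A_0$. By restriction of functions to $K$, the representations $i_Q^G\rho_\lambda$ are realized on a space independent of $\lambda$.

**1.1** Let $\rho$ be a representation of finite length of a Levi subgroup $L$, and let $Q=LV$ and $Q'=LV'$ lie in $\mathcal P(L)$. The operator $J_{Q'|Q}(\rho_\lambda):i_Q^G\rho_\lambda\to i_{Q'}^G\rho_\lambda$ is given by

$$(J_{Q'|Q}f)(g)=\int_{(V\cap V')\backslash V'}f(vg)\,dv$$

when $\mathrm{Re}(\lambda,\alpha)$ is large for all $\alpha\in\Sigma(Q)\cap\Sigma(\overline{Q'})$. It extends meromorphically in $\lambda$. For a reduced root $\alpha$ of $A_L$, let $L_\alpha$ be the Levi subgroup generated by $L$ and the root groups of the multiples of $\alpha$. Let $P_\alpha\in\mathcal P^{L_\alpha}(L)$ be the parabolic subgroup with root $\alpha$.

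We use the following facts [W, IV.1–IV.3]. Positive constants coming from Haar measures play no role and are ignored.

(a) $J_{Q'|Q}$ is functorial in $\rho$.

(b) If $\Sigma(Q)\cap\Sigma(\overline{Q'})\cap\Sigma(Q'')$ is empty, then $J_{Q''|Q'}J_{Q'|Q}=J_{Q''|Q}$. If $Q$ and $Q'$ lie in a common parabolic subgroup with Levi factor $N$, then $J_{Q'|Q}$ is induced from the operator $J_{Q'\cap N|Q\cap N}$ of $N$. Hence $J_{Q'|Q}$ is a product, over $\alpha\in\Sigma(Q)\cap\Sigma(\overline{Q'})$, of operators induced from the groups $L_\alpha$. The factor attached to $\alpha$ depends on $\lambda$ only through $(\lambda,\alpha)$.

(c) If $R\in\mathcal P^M(L)$, if $P=MU$ and $P'=MU'$ lie in $\mathcal P(M)$, and if $\lambda\in a^*_{M,\mathbb C}$, then $J_{P'|P}((i_R^M\rho)_\lambda)=J_{RU'|RU}(\rho_\lambda)$.

(d) If $\rho$ is tempered, $J_{Q'|Q}(\rho_\lambda)$ is holomorphic where $\mathrm{Re}(\lambda,\alpha)>0$ for all $\alpha\in\Sigma(Q)\cap\Sigma(\overline{Q'})$.

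(e) If $\sigma$ is irreducible and supercuspidal, $J_{P_\alpha|\overline P_\alpha}(\sigma_\lambda)J_{\overline P_\alpha|P_\alpha}(\sigma_\lambda)$ is a scalar $j_\alpha(\sigma,\lambda)$, not identically zero. One has $\mu_\alpha=j_\alpha^{-1}$.

By (b), the operator $J_{Q'|Q}(\rho_\lambda)$ restricts to a meromorphic function on the line $\mathbb C\eta$ whenever $(\eta,\alpha)\neq0$ for all $\alpha\in\Sigma(Q)\cap\Sigma(\overline{Q'})$.

**1.2** Jacquet modules need not be semisimple, so we have to extend (e).

**Lemma:** *Let $\rho$ be a supercuspidal representation of $L$ of finite length. There are meromorphic functions $j_\alpha(\rho,\lambda)$ of $(\lambda,\alpha)$, with values in $\mathrm{End}_L(\rho)$, which have the following properties.*

*(i) $j_\alpha(\rho,\lambda)$ preserves every subrepresentation of $\rho$ and acts on each irreducible subquotient $\sigma'$ by the scalar $j_\alpha(\sigma',\lambda)$.*

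*(ii) For $Q_1,Q_2,Q_3\in\mathcal P(L)$,*

$$J_{Q_3|Q_2}J_{Q_2|Q_1}=i_{Q_3}^G\Big(\prod_{\alpha\in\Sigma(Q_1)\cap\Sigma(\overline{Q_2})\cap\Sigma(Q_3)}j_\alpha(\rho,\lambda)\Big)\,J_{Q_3|Q_1}.$$

*Proof:* Write $i=i_{P_\alpha}^{L_\alpha}$ and $r=r_{P_\alpha}^{L_\alpha}$. By the geometric lemma [BZ], the kernel of the evaluation map $r\,i\rho_\lambda\to\rho_\lambda$ is either zero or isomorphic to $s(\rho_\lambda)$, where $s$ acts on $a_L^*$ as the reflection in $\alpha$. For $\mathrm{Re}(\lambda,\alpha)$ large, central characters show that $s(\rho_\lambda)$ and $\rho_\lambda$ have no common irreducible subquotient. By Frobenius reciprocity, every endomorphism of $i\rho_\lambda$ is then of the form $i(u)$ for a unique $u\in\mathrm{End}_L(\rho)$.

The operators $i(u)$ form a finite dimensional space which does not depend on $\lambda$. By meromorphic continuation,

$$J_{P_\alpha|\overline P_\alpha}J_{\overline P_\alpha|P_\alpha}=i(j_\alpha(\rho,\lambda))$$

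for a meromorphic function $j_\alpha(\rho,\cdot)$. By 1.1(a) this function is functorial in $\rho$, which gives (i). It also follows that the $j_\alpha$ commute with each other and with the operators $J$.

For (ii), choose a minimal gallery $Q_2=S_0,S_1,\dots,S_d=Q_3$. Let $\alpha_k$ be the root in $\Sigma(S_k)\cap\Sigma(\overline{S_{k-1}})$. The $\alpha_k$ run once through $\Sigma(Q_3)\cap\Sigma(\overline{Q_2})$.

If $\alpha_k\notin\Sigma(Q_1)$, then $J_{S_k|S_{k-1}}J_{S_{k-1}|Q_1}=J_{S_k|Q_1}$. If $\alpha_k\in\Sigma(Q_1)$, then $J_{S_{k-1}|Q_1}=J_{S_{k-1}|S_k}J_{S_k|Q_1}$, so the same product equals $i_{S_k}^G(j_{\alpha_k})J_{S_k|Q_1}$. Induction on $k$ finishes the proof. $\square$

**1.3** Let $\mathcal O$ be the ring of convergent power series in $t$, and $\mathcal K$ its field of fractions. Let $H$ be a Levi subgroup of $G$. An *$H$-lattice* is a smooth $\mathcal O[H]$-module $\mathcal V$ such that $\mathcal V/t\mathcal V$ has finite length and $\mathcal V^{K'}$ is free of finite rank for every compact open subgroup $K'$. Nakayama's lemma, applied to each $\mathcal V^{K'}$, shows that $\mathcal V$ is finitely generated.

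A *meromorphic isomorphism* from $\mathcal V$ to $\mathcal V'$ is an isomorphism of $\mathcal K[H]$-modules $\phi:\mathcal V\otimes\mathcal K\to\mathcal V'\otimes\mathcal K$. By finite generation, $\phi\mathcal V$ and $\mathcal V'$ have a common submodule $\mathcal U$ of finite colength, for instance $t^a\mathcal V'$ with $a$ large. The class

$$\mathrm{div}\,\phi=[\mathcal V'/\mathcal U]-[\phi\mathcal V/\mathcal U]$$

in the Grothendieck group of complex representations of $H$ of finite length does not depend on $\mathcal U$. It has the following properties.

(a) $\mathrm{div}(\phi'\phi)=\mathrm{div}\,\phi'+\mathrm{div}\,\phi$. Multiplication by $u\in\mathcal K^\times$ has divisor $\mathrm{ord}(u)\,[\mathcal V/t\mathcal V]$.

(b) Suppose that $\mathcal V$ and $\mathcal V'$ have finite filtrations whose graded pieces are lattices. Suppose that a $\mathcal K[H]$-linear map $\phi$ respects the filtrations and induces meromorphic isomorphisms $\phi_k$ of the graded pieces. Then $\phi$ is a meromorphic isomorphism and $\mathrm{div}\,\phi=\sum_k\mathrm{div}\,\phi_k$.

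(c) If $r_Q^H\mathcal V$ and $r_Q^H\mathcal V'$ are lattices, then $r_Q^H(\mathrm{div}\,\phi)=\mathrm{div}(r_Q^H\phi)$.

Property (a) is immediate. For (b) and (c), multiply $\phi$ by a power of $t$ so that $\phi\mathcal V\subseteq\mathcal V'$. Then $\mathrm{div}\,\phi$ is the class of the cokernel, and the assertions follow from the snake lemma and the exactness of $r_Q^H$.

**1.4** From now on we fix $P=MU$, an irreducible representation $\pi$ of $M$, and $\eta\in a_M^{*+}$. We also fix a Levi subgroup $L\subseteq M$ and an irreducible supercuspidal representation $\sigma$ of $L$, such that $\pi$ embeds in $i_R^M\sigma$ for some $R\in\mathcal P^M(L)$.

If $\rho$ is a representation of finite length of a Levi subgroup of $M$, let $\tilde\rho$ be the lattice $\rho\otimes\mathcal O$, on which the group acts by $\rho_{t\eta}$. For $P'\in\{P,\overline P\}$, put $\mathcal I_{P'}=i_{P'}^G\tilde\pi$. This is a $G$-lattice whose reduction modulo $t$ is $i_{P'}^G\pi$. It is spanned over $\mathcal O$ by the *flat* sections, those whose restriction to $K$ does not depend on $t$.

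By 1.1(a) and (c), the operator $J=J_{\overline P|P}(\pi_{t\eta})$ is the restriction of $J_{R\overline U|RU}(\sigma_{t\eta})$. In particular it is meromorphic in $t$. By Lemma 1.2, its composite with $J_{P|\overline P}(\pi_{t\eta})$, in either order, is a non-zero scalar in $\mathcal K$. So $J$ is a meromorphic isomorphism from $\mathcal I_P$ to $\mathcal I_{\overline P}$, and we can define

$$\partial\pi=\mathrm{div}\,J .$$

**1.5** Suppose that $J$ is holomorphic at $t=0$. The *Jantzen filtration* of $I=i_P^G\pi$ consists of the images $I^k$ in $I$ of the modules

$$\mathcal I^k=\{f\in\mathcal I_P: Jf\in t^k\mathcal I_{\overline P}\}.$$

Note that $I^1=\ker J(0)$.

**Lemma:** *If $J$ is holomorphic at $t=0$, then $\partial\pi=\sum_{k\ge1}[I^k]$.*

*Proof:* Here $\partial\pi$ is the class of $X=\mathcal I_{\overline P}/J\mathcal I_P$. Let $X_k$ be the kernel of $t^k$ on $X$. For $k\ge1$, the map $f\mapsto t^{-k}Jf$ sends $\mathcal I^k$ onto $X_k$. As $J$ is injective, the image of $f$ lies in $X_{k-1}$ if and only if $f\in t\mathcal I_P$. Hence $I^k\cong X_k/X_{k-1}$. Since $X_k=X$ for large $k$, the lemma follows. $\square$

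**2.** In this section we compute the Jacquet modules of $\partial\pi$, for an arbitrary irreducible $\pi$.

**2.1** For an irreducible supercuspidal representation $\sigma'$, let $m_\alpha(\sigma')$ be the order of the pole of $\mu_\alpha(\sigma',\cdot)$ at $0$, a zero being counted negatively. If $(\eta,\alpha)\ne0$, this is the order of $j_\alpha(\sigma',t\eta)$ at $t=0$. (By [Si] it equals $1$, $0$ or $-2$. This is not needed in the proofs.)

For $R\in\mathcal P^M(L)$ and $Q\in\mathcal P(L)$, put

$$n(R)=[\,r_R^M\pi:\sigma\,],\qquad m(Q)=\sum_{\alpha\in\Sigma(Q)\cap\Sigma_L(P)}m_\alpha(\sigma).$$

Define $e_\alpha(\pi)$ and $C(\pi,\cdot)$ by the formulas given for $\tau$ at the beginning, and put

$$\Lambda(\pi)=\sum_{Q\in\mathcal P(L)}n(Q\cap M)\,m(Q)=\sum_{\alpha\in\Sigma_L(P)}e_\alpha(\pi)\,m_\alpha(\sigma).$$

Let $W_\sigma$ be the stabilizer of the class of $\sigma$ in $N_G(L)/L$, and let $W^M_\sigma$ be its stabilizer in $N_M(L)/L$. The group $W_\sigma$ acts freely on $\mathcal P(L)$. By transport of structure, $n(Q\cap M)$ and $m(Q)$ depend only on the $W^M_\sigma$-orbit of $Q$.

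**2.2** Fix $Q=LV\in\mathcal P(L)$. Let $\mathcal W\subset N_G(A_0)$ be a set of representatives of $W^M\backslash W^G/W^L$. It represents both $P\backslash G/Q$ and $\overline P\backslash G/Q$. For $w\in\mathcal W$, write $wQw^{-1}=Q_w=L_wV_w$, and let $\mathcal W_0$ be the set of those $w$ with $L_w\subseteq M$.

For $w\in\mathcal W_0$, put $R_w=Q_w\cap M$ and $\rho_w=r^M_{R_w}\pi$. This representation of $L_w$ has finite length. By the uniqueness of the supercuspidal support, it is supercuspidal (possibly zero). Let $\mathcal E_w$ be $\tilde\rho_w$, regarded as an $L$-lattice through conjugation by $w$, and put $\mathcal E=\bigoplus_{w\in\mathcal W_0}\mathcal E_w$.

Let $P'=MU'$ be $P$ or $\overline P$. For $f\in\mathcal I_{P'}$, let $f_w(g)$ be the image of $f(g)$ in $\tilde\rho_w$. Then $f_w\in i^G_{R_wU'}\tilde\rho_w$. Every root in $\Sigma(R_wU')\cap\Sigma(\overline{Q_w})$ occurs in $\mathrm{Lie}(U')$, and is therefore not orthogonal to $\eta$. So we may put

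$$\Phi_{P',w}(f)=\big(J_{Q_w|R_wU'}f_w\big)(w)\ \in\ \mathcal E_w\otimes\mathcal K .$$

Since $J_{Q_w|R_wU'}f_w$ belongs to a representation induced from $Q_w$, this map factors through an $L$-equivariant map on $r_Q^G\mathcal I_{P'}$. Let $\Phi_{P'}=(\Phi_{P',w})_{w\in\mathcal W_0}$.

**Proposition:** *The module $r_Q^G\mathcal I_{P'}$ is a lattice, $\Phi_{P'}$ is a meromorphic isomorphism from it to $\mathcal E$, and $\mathrm{div}\,\Phi_{P'}=0$.*

*Proof:* Number the elements $w_1,w_2,\dots$ of $\mathcal W$ so that each $Y_k=\bigcup_{l\le k}P'w_lQ$ is open. Let $\mathcal F_k\subseteq\mathcal I_{P'}$ be the $Q$-stable submodule of functions vanishing outside $Y_k$. It is spanned by flat sections. By exactness, the $r_Q^G\mathcal F_k$ filter $r_Q^G\mathcal I_{P'}$.

If $w=w_k\notin\mathcal W_0$, the geometric lemma shows that $r_Q^G(\mathcal F_k/\mathcal F_{k-1})$ is induced from the Jacquet module of $\tilde\pi$ for the Levi subgroup $M\cap L_w$. This is a proper Levi subgroup of $L_w$, so its split center has larger dimension than $A_L$. The Jacquet module therefore vanishes.

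Now let $w=w_k\in\mathcal W_0$. For flat $f$, the value $\Phi_{P',w}(f)$ is a meromorphic function of $t\in\mathbb C$. When $\mathrm{Re}(t\eta)$ lies deep in the chamber of $P'$, it is given by

$$\Phi_{P',w}(f)=\int_{(V_w\cap P')\backslash V_w}f_w(vw)\,dv.\tag{2.1}$$

The integral involves only the values of $f$ on $P'wQ$. So $\Phi_{P',w}$ vanishes on $\mathcal F_{k-1}$.

If $f\in\mathcal F_k$ is flat, its restriction to $P'wQ$ has compact support modulo $P'$, because this double coset is closed in $Y_k$. Since $L_w\subseteq P'$, we have $P'\backslash P'wQ\cong(V_w\cap P')\backslash V_w$. The integral (2.1) is thus a finite sum and is entire in $t$. So (2.1) holds for all $t$, and by $\mathcal O$-linearity it holds on all of $\mathcal F_k$.

The map $f\mapsto(v\mapsto f(vw))$ identifies $\mathcal F_k/\mathcal F_{k-1}$ with the representation of $V_w$ compactly induced from the restriction of $\tilde\pi$ to $V_w\cap P'$. Integration identifies the $V_w$-coinvariants of this representation with the $(V_w\cap M)$-coinvariants of $\tilde\pi$. Hence $\Phi_{P',w}$ induces an isomorphism of lattices

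$$r_Q^G(\mathcal F_k/\mathcal F_{k-1})\ \xrightarrow{\ \sim\ }\ \mathcal E_w .$$

Filter $\mathcal E$ by the sums of the $\mathcal E_{w_l}$ with $l\le k$ and $w_l\in\mathcal W_0$. We have shown that $\Phi_{P'}$ respects the filtrations and induces isomorphisms of lattices on the graded pieces. The proposition follows from 1.3(b). $\square$

**2.3 Theorem:** *For every $Q\in\mathcal P(L)$,*

$$[\,r_Q^G(\partial\pi):\sigma\,]=\sum_{w\in W_\sigma^M\backslash W_\sigma}n(wQ\cap M)\,m(wQ).\tag{2.2}$$

*Consequently*

$$\sum_{Q\in\mathcal P(L)}[\,r_Q^G(\partial\pi):\sigma\,]=[W_\sigma:W_\sigma^M]\ \Lambda(\pi).\tag{2.3}$$

*Proof:* Let $w\in\mathcal W_0$ and $f\in\mathcal I_P$. Applying 1.1(a) and (c) to the canonical map $\pi\to i^M_{R_w}\rho_w$ gives

$$(Jf)_w=J_{R_w\overline U|R_wU}f_w .$$

Now apply Lemma 1.2(ii) with $Q_1=R_wU$, $Q_2=R_w\overline U$ and $Q_3=Q_w$. As $\Sigma(Q_1)\cap\Sigma(\overline{Q_2})=\Sigma_{L_w}(P)$, we obtain

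$$\Phi_{\overline P,w}(Jf)=j_w\,\Phi_{P,w}(f),\qquad j_w=\prod_{\alpha\in\Sigma(Q_w)\cap\Sigma_{L_w}(P)}j_\alpha(\rho_w,t\eta).$$

In other words,

$$r_Q^G(J)=\Phi_{\overline P}^{-1}\circ\Big(\bigoplus_{w\in\mathcal W_0}j_w\Big)\circ\Phi_P .$$

By Proposition 2.2 and 1.3(a), (c), the class $r_Q^G(\partial\pi)$ is the sum of the divisors of the $j_w$. We compute these with a composition series of $\rho_w$, using Lemma 1.2(i) and 1.3(b). The result is

$$r_Q^G(\partial\pi)=\sum_{w\in\mathcal W_0}\ \sum_{\sigma'}\,[\rho_w:\sigma']\Big(\sum_{\alpha\in\Sigma(Q_w)\cap\Sigma_{L_w}(P)}m_\alpha(\sigma')\Big)\,[w^{-1}\sigma'].$$

It remains to take the coefficient of $\sigma$. The term indexed by $w$ contributes only if $w\sigma$ occurs in $\rho_w$. In that case $(L_w,w\sigma)$ lies in the supercuspidal support of $\pi$, so it is conjugate to $(L,\sigma)$ by an element of $M$. This element can be taken in $N_M(A_0)$, because the maximal split tori of $L$ are conjugate under $L$.

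The double coset of $w$ thus contains an element normalizing $(L,\sigma)$, and we may assume that $w$ was chosen to be such an element. Its contribution is then $n(wQ\cap M)\,m(wQ)$. Two elements of $N_G(A_0)$ normalizing $(L,\sigma)$ define the same double coset if and only if they define the same element of $W^M_\sigma\backslash W_\sigma$. This proves (2.2).

Summing over $Q$ gives (2.3), since each $w\in W_\sigma$ permutes $\mathcal P(L)$. $\square$

**2.4** *Remark:* Every supercuspidal subquotient of a Jacquet module of $i_P^G\pi$ is conjugate to $\sigma$. So (2.2) determines all the supercuspidal Jacquet modules of $\partial\pi$.

It also gives a reducibility test for an arbitrary irreducible $\pi$. If $i_P^G\pi$ is irreducible, then $\partial\pi=c\,[i_P^G\pi]$ for an integer $c$. By the geometric lemma, this forces

$$\sum_{w\in W_\sigma^M\backslash W_\sigma}n(wQ\cap M)\,\big(m(wQ)-c\big)=0\qquad\text{for all }Q\in\mathcal P(L).$$

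**3.** We now prove the criterion. We use Langlands' theorem in the following form [Re, VII.4.2]. If $\tau$ is an irreducible tempered representation of $M_1$ and $\nu$ lies in the open chamber of $P_1\in\mathcal P(M_1)$, then the image of $J_{\overline P_1|P_1}(\tau_\nu)$ is the unique irreducible quotient of $i_{P_1}^G\tau_\nu$. Every irreducible representation arises in this way, from data which are unique up to conjugacy.

Write $\pi$ as the Langlands quotient of $i^M_{R_1}\tau_\nu$, with $R_1\in\mathcal P^M(M_1)$. We call $\pi$ *$P$-positive* if $(\nu,\alpha)>0$ for all $\alpha\in\Sigma_{M_1}(P)$. The set

$$\Omega(\pi)=\{\lambda\in a^*_{M,\mathbb C}:\pi_\lambda\text{ is }P\text{-positive}\}$$

is open. If $\pi$ is tempered, it consists of the $\lambda$ with $\mathrm{Re}\,\lambda\in a_M^{*+}$.

**3.1 Lemma:** *If $\pi$ is $P$-positive, then $J$ is holomorphic at $t=0$ and the image of $J(0)$ is irreducible.*

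*Proof:* Put $P_1=R_1U$. Then $\nu$ lies in the open chamber of $P_1$. Factor the operator $J_{\overline R_1|R_1}(\tau_\nu)$ of $M$ as $\iota\circ p$, where $p$ is a surjection onto $\pi$ and $\iota$ is an injection. By 1.1(a), (b) and (c),

$$J_{\overline P_1|P_1}(\tau_{\nu+t\eta})=i_{\overline P}^G(\iota)\circ J\circ i_P^G(p).$$

On functions on $K$, the two outer maps do not depend on $t$. The first is injective and the second is surjective. The left hand side is holomorphic at $t=0$ by 1.1(d), and its image at $t=0$ is irreducible by Langlands' theorem. The same is therefore true of $J$. $\square$

**3.2 Theorem:** *Let $\pi$ be an irreducible representation of $M$.*

*(a) Suppose that $\pi$ is $P$-positive. Then $\Lambda(\pi)\ge0$, and the length of $i_P^G\pi$ is at most $1+\Lambda(\pi)/|W^M_\sigma|$. Choose any $R\in\mathcal P^M(L)$ with $n(R)\neq0$, and put $Q=RU$. The following are equivalent:*

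*(i) $i_P^G\pi$ is irreducible;*

*(ii) $\sum_{\alpha\in\Sigma_L(P)}e_\alpha(\pi)\,m_\alpha(\sigma)=0$;*

*(iii) $\sum_{w\in W^M_\sigma\backslash W_\sigma}n(wQ\cap M)\,m(wQ)=0$.*

*(b) The function $C(\pi,\cdot)^{-1}$ is holomorphic on $\Omega(\pi)$. It vanishes at $\lambda\in\Omega(\pi)$ if and only if $i_P^G\pi_\lambda$ is reducible.*

*In particular, if $\tau$ is an irreducible tempered representation of $M$ and $\nu\in a_M^{*+}$, then $i_P^G\tau_\nu$ is irreducible if and only if $C(\tau,\cdot)$ is regular at $\nu$.*

*Proof:* (a) Put $I=i_P^G\pi$. By Lemmas 1.5 and 3.1, we have $\partial\pi=\sum_{k\ge1}[I^k]$, and $I/I^1$ is irreducible. So both sides of (2.2) are non-negative for every element of $\mathcal P(L)$, and $\Lambda(\pi)\ge0$ by (2.3).

If $I$ is irreducible, then $I^1=0$, so $\partial\pi=0$ and (ii) follows from (2.3). If (ii) holds, all the non-negative terms on the left of (2.3) vanish, and (2.2) gives (iii).

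Suppose that $I$ is reducible, so that $I^1\ne0$. By Frobenius reciprocity, the inclusion $I^1\subseteq i_P^G\pi$ gives a non-zero map $r_P^GI^1\to\pi$, which is surjective. Applying $r_R^M$, we get

$$[\,r_Q^G(\partial\pi):\sigma\,]\ \ge\ [\,r_Q^GI^1:\sigma\,]\ \ge\ n(R)\ >\ 0 .$$

By (2.2), condition (iii) fails. This proves the equivalence.

Every irreducible subquotient $\pi'$ of $I$ has supercuspidal support $(L,\sigma)$. So the function $Q'\mapsto[r_{Q'}^G\pi':\sigma]$ on $\mathcal P(L)$ is not zero. It is $W_\sigma$-invariant, hence its sum is at least $|W_\sigma|$. By (2.3), the length of $I^1$ is at most $\Lambda(\pi)/|W_\sigma^M|$.

(b) Replacing $(\pi,\sigma)$ by $(\pi_\lambda,\sigma_\lambda)$ changes neither the $n(R)$ nor the $e_\alpha$. So $\Lambda(\pi_\lambda)$ is the order of $C(\pi,\lambda+t\eta)^{-1}$ at $t=0$.

The divisor of $C(\pi,\cdot)^{-1}$ is a locally finite combination of affine hyperplanes $(\lambda,\alpha)=\text{const}$, with $\alpha\in\Sigma_L(P)$. None of them is parallel to $\eta$. Hence $\Lambda(\pi_\lambda)$ is the sum of the multiplicities of the hyperplanes through $\lambda$.

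Take $\lambda\in\Omega(\pi)$ on just one of these hyperplanes. Then (a) shows that its multiplicity is non-negative. So $C(\pi,\cdot)^{-1}$ is holomorphic on $\Omega(\pi)$, and it vanishes at $\lambda$ if and only if $\Lambda(\pi_\lambda)>0$. By (a), this means that $i_P^G\pi_\lambda$ is reducible. $\square$

**3.3** The usual factorization of the long intertwining operator removes the positivity condition for tempered data. For $\nu\in a_M^*$, let $M_\nu\supseteq M$ be the Levi subgroup whose roots are those orthogonal to $\nu$. For a reduced root $\beta$ of $A_M$, let $C_\beta(\tau,\cdot)$ be the function $C$ formed in $M_\beta$, with respect to the parabolic subgroup with root $\beta$.

**Corollary:** *Let $\tau$ be an irreducible tempered representation of $M$, and let $\nu\in a_M^*$ be arbitrary. Then $i_P^G\tau_\nu$ is irreducible if and only if both of the following hold:*

*(i) the tempered representation $i^{M_\nu}_{P\cap M_\nu}\tau$ is irreducible;*

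*(ii) $C_\beta(\tau,\cdot)$ is regular at $\nu$ for every reduced root $\beta$ of $A_M$ with $(\nu,\beta)>0$.*

*Proof:* The class of a parabolically induced representation in the Grothendieck group does not depend on the parabolic subgroup. So we may assume that $(\nu,\beta)\ge0$ for all $\beta\in\Sigma(P)$. Condition (i) is necessary by induction in stages, and we assume it from now on.

Then $i_P^G\tau_\nu$ is a standard module induced from $M_\nu$. It is irreducible if and only if its long intertwining operator is injective. By 1.1(b), (c) and (d), this operator is a product of operators, holomorphic at $\nu$, induced from the groups $M_\beta$ with $(\nu,\beta)>0$.

On the vectors fixed by a compact open subgroup, all these factors are maps between spaces of the same finite dimension. So the product is injective if and only if each factor is. The factor attached to $\beta$ is injective if and only if the standard module $i_{P_\beta}^{M_\beta}\tau_\nu$ is irreducible. Now apply Theorem 3.2 in $M_\beta$. $\square$

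For square-integrable $\tau$, condition (i) says that the Knapp–Stein $R$-group of $\tau$ in $M_\nu$ is trivial.

**4.** We end with some cases in which the criterion can be written out.

**4.1** Let $\tau=\mathrm{St}_M\otimes\chi$, where $\mathrm{St}_M$ is the Steinberg representation and $\chi$ is a unitary character of $M$. Take for $L$ the minimal Levi subgroup, choose $R_0\in\mathcal P^M(L)$, and put $\sigma=\delta_{R_0}^{1/2}\chi$. Then $n(R_0)=1$ and all other $n(R)$ vanish. Hence

$$e_\alpha(\tau)=\#\{Q\in\mathcal P(L): Q\cap M=R_0,\ \alpha\in\Sigma(Q)\},$$

which depends only on the relative root system and on $M$.

By Aubert duality [A], $i_P^G\chi_\nu$ is irreducible if and only if $i_P^G\tau_\nu$ is. So 3.2 and 3.3 give a criterion for every degenerate principal series of every $G$, in terms of rank one principal series and an $R$-group.

**4.2** Let $F$ have characteristic $0$. Let $G$ be the special orthogonal group of a quadratic space of Witt index $\ell+1$, with anisotropic kernel of dimension $d\in\{1,3\}$. Its relative roots are $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm\varepsilon_i$, for $0\le i,j\le\ell$ and $i\neq j$. Let $M=GL_1\times G'$ be the Levi subgroup whose roots do not involve $\varepsilon_0$.

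Let $\tau$ be trivial on $GL_1$ and tempered on $G'$. Suppose that its Jacquet module for the standard minimal parabolic subgroup $R_0$ of $M$ is the single character

$$\sigma=1\otimes|\cdot|^{x_1}\otimes\dots\otimes|\cdot|^{x_\ell}\otimes1,\qquad x_i\in\mathbb R .$$

Write $\tau_s$ for $\tau_{s\varepsilon_0}$, with $s>0$.

Put $h_k(\pm k)=1$, $h_k(0)=-2$, and $h_k(x)=0$ for all other real $x$. By the rank one theory, the integer $m_\alpha$ is given by $h_1$ for the long roots and by $h_{d/2}$ for the short ones.

The $R$ with $n(R)\ne0$ form the $W^M_\sigma$-orbit of $R_0$. The $Q$ with $Q\cap M=R_0$ correspond to the $2\ell+2$ positions of $\varepsilon_0$ relative to $\varepsilon_1>\dots>\varepsilon_\ell>0>-\varepsilon_\ell>\dots>-\varepsilon_1$. Counting them gives

$$\frac{\Lambda(\tau_s)}{|W^M_\sigma|}=(\ell+1)\,h_{d/2}(s)+\sum_{i=1}^{\ell}\Big(i\,h_1(s-x_i)+(2\ell+2-i)\,h_1(s+x_i)\Big).\tag{4.1}$$

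Take $d=1$ and $\ell=3$, so that $G$ is the split group $SO_9$. The Iwahori–Hecke algebra of $SO_7$ has a character which is of Steinberg type on the long simple roots and of trivial type on the short one. It defines a non-generic square-integrable $\tau$ with $x=(\tfrac32,\tfrac12,-\tfrac12)$; see [Bo]. Formula (4.1) becomes

$$h_1(s-\tfrac32)+7h_1(s-\tfrac12)+9h_1(s+\tfrac12)+7h_1(s+\tfrac32)+4h_{1/2}(s).$$

Its values at $s=\tfrac12,\tfrac32,\tfrac52$ are $0,5,1$, and it vanishes at all other $s>0$. So $i_P^G\tau_s$ is reducible exactly for $s=\tfrac32$ and $s=\tfrac52$.

Now let $\tau'$ be the generic representation with the same supercuspidal support. It is square-integrable by [HM] and [HO], and it has the same $\mu$-function as $\tau$. In the multiplicative formula for its local coefficient at $s=\tfrac12$, the roots $\varepsilon_0-\varepsilon_3$, $\varepsilon_0$, $\varepsilon_0+\varepsilon_2$ give simple poles, and the roots $\varepsilon_0-\varepsilon_2$, $\varepsilon_0+\varepsilon_3$ give simple zeros. So $i_P^G\tau'_{1/2}$ is reducible, while $i_P^G\tau_{1/2}$ is not. No criterion which involves only the supercuspidal support or the $\mu$-function can therefore exist.

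**4.3** Take $d=3$ and $\ell=1$, so that $G$ is the non-split form of $SO_7$. Let $\tau$ be the Steinberg representation, for which $x_1=\tfrac32$. Then (4.1) reads

$$h_1(s-\tfrac32)+2h_{3/2}(s)+3h_1(s+\tfrac32),$$

which equals $1$ at $s=\tfrac12$. By 3.2, the module $I=i_P^G\tau_{1/2}$ has length two.

By (2.2), the Jacquet module of its irreducible submodule $I^1$ for the standard minimal parabolic subgroup is the single character $|\cdot|^{1/2}\otimes|\cdot|^{3/2}\otimes1$. So the Jacquet module of $I^1$ for the Levi subgroup $GL_2\times SO_3$ is the character $|\det|\otimes1$, and $I^1$ embeds in the representation induced from it.

Consider Whittaker functionals for a non-degenerate character of the unipotent radical of a minimal parabolic subgroup. They are hereditary under parabolic induction [BH, 2.2]. Hence $I^1$ has none, while $I$ has a one-dimensional space of them. The Langlands quotient of $I$ is therefore generic, with a unique Whittaker model, although $I$ is reducible. It is not a subrepresentation of $I$, since $I$ has a unique irreducible quotient.

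So the standard module conjecture does not extend to groups which are not quasi-split, even under a multiplicity one hypothesis. Neither does the generalized injectivity conjecture, whose extension is proposed as Conjecture C(a) in the arXiv version of [So1]. A failure of generalized injectivity for affine Hecke algebras with general parameters was observed earlier in [OS].

**4.4** *Remark:* Suppose that $F$ has characteristic $0$, that $G$ is quasi-split and that $\tau$ is generic. Comparing 3.2 with [HM] and [HO] shows that $C(\tau,\cdot)$ and the local coefficient have their poles at the same points of $a_M^{*+}$. We do not have a direct proof of this, so the present paper does not give a new proof of the standard module conjecture.

## References

[A] A.-M. Aubert, *Dualité dans le groupe de Grothendieck de la catégorie des représentations lisses de longueur finie d'un groupe réductif $p$-adique*, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).

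[BZ] I. N. Bernstein, A. V. Zelevinsky, *Induced representations of reductive $p$-adic groups I*, Ann. Sci. École Norm. Sup. 10 (1977).

[Bo] A. Borel, *Admissible representations of a semi-simple group over a local field with vectors fixed under an Iwahori subgroup*, Invent. Math. 35 (1976).

[BH] C. J. Bushnell, G. Henniart, *Generalized Whittaker models and the Bernstein center*, Amer. J. Math. 125 (2003).

[CSh] W. Casselman, F. Shahidi, *On irreducibility of standard modules for generic representations*, Ann. Sci. École Norm. Sup. 31 (1998).

[Ci] D. Ciubotaru, *Jantzen filtrations for graded affine Hecke algebras*, arXiv:2609.03651.

[D] J. Droschl, *Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles*, arXiv:2608.29312.

[HM] V. Heiermann, G. Muić, *On the standard modules conjecture*, Math. Z. 255 (2007).

[HO] V. Heiermann, E. Opdam, *On the tempered $L$-function conjecture*, Amer. J. Math. 135 (2013).

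[J] J. C. Jantzen, *Moduln mit einem höchsten Gewicht*, Lecture Notes in Math. 750, Springer, 1979.

[Ka] S. Kato, *Irreducibility of principal series representations for Hecke algebras of affine type*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[Le] B. Leclerc, *Dual canonical bases, quantum shuffles and $q$-characters*, Math. Z. 246 (2004).

[Lu] C. Luo, *Muller type irreducibility criterion for generalized principal series*, arXiv:1903.07278.

[M] G. Muić, *Reducibility of standard representations*, Pacific J. Math. 222 (2005).

[MT] G. Moss, J. Trias, *The universal Harish-Chandra $j$-function*, arXiv:2509.20169.

[Mu] I. Muller, *Intégrales d'entrelacement pour un groupe de Chevalley sur un corps $p$-adique*, Lecture Notes in Math. 739, Springer, 1979.

[OS] E. Opdam, M. Solleveld, *Hermitian duals and generic representations for affine Hecke algebras*, arXiv:2309.04829.

[Re] D. Renard, *Représentations des groupes réductifs $p$-adiques*, Cours Spécialisés 17, Soc. Math. France, 2010.

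[Ro] J. D. Rogawski, *On modules over the Hecke algebra of a $p$-adic group*, Invent. Math. 79 (1985).

[Si] A. J. Silberger, *Special representations of reductive $p$-adic groups are not integrable*, Ann. of Math. 111 (1980).

[So1] M. Solleveld, *On submodules of standard modules*, arXiv:2309.10401.

[So2] M. Solleveld, *Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan–Lusztig conjecture*, J. Algebra (2025).

[SV] B. Speh, D. A. Vogan, *Reducibility of generalized principal series representations*, Acta Math. 145 (1980).

[W] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu 2 (2003).

[Z] A. V. Zelevinsky, *Induced representations of reductive $p$-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
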